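\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\cof{\operatorname{cof}}
\def\Lie{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{defn}{Definition}
\newtheorem*{remk}{Remark}

\begin{document}
\title{A flexible analytic sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct real-analytic embedded spheres in Euclidean three-space that admit a nontrivial real-analytic isometric deformation. Their metric is invariant under a circle group although they are not surfaces of revolution, and the deformation makes them slide along themselves. This disproves Euler's rigidity conjecture, in its usual form for parametrized surfaces, even in the analytic category. It also provides closed analytic surfaces to which S\'evennec's differential triality applies without degenerating.
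\end{abstract}

\section{Introduction}

Euler conjectured that a closed surface cannot be bent without being stretched or torn. The problem, for which see \cite{Yau,Ghomi} and \cite[Ch.~12]{Spivak}, can be formulated as follows.

Let $S$ be a closed surface. Two maps $f,f':S\to\R^3$ are \emph{congruent} if $f'=A\circ f$ for an isometry $A$ of $\R^3$. An embedding $f$ is \emph{flexible} if it belongs to a continuous family $(f_s)$ of embeddings that induce the same metric and are not all congruent. The conjecture says that no smooth embedding is flexible. The velocity $\dot f$ of a smooth family of this kind satisfies
\begin{equation}\label{eq:inf}
df\cdot d\dot f=0 .
\end{equation}
A solution of \eqref{eq:inf} is an infinitesimal isometric deformation. It is called trivial if $\dot f=a\times f+b$ with $a,b\in\R^3$.

S\'evennec \cite{Sev} interprets \eqref{eq:inf} as the total isotropy of the immersion
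$$\phi=(f:1:\dot f:-f\cdot\dot f)$$
into the projective quadric of signature $(4,4)$. He proves that $\phi$ and its two Gauss maps $\phi_\pm$ play symmetric roles wherever they are immersions. This differential triality explains why Darboux's sequence of twelve surfaces closes up. The theory is local, and he asks whether it has a nondegenerate analytic instance on a closed surface, as a step towards Euler's problem. We obtain such an instance as the velocity of a finite deformation.

Let $\Sigma$ be the unit sphere, and $R_s$ the rotation of angle $s$ about its vertical axis.

\begin{thm}\label{th:main}
There exist a real-analytic metric $g$ on $\Sigma$, invariant under all the $R_s$, a real-analytic isometric embedding $f:(\Sigma,g)\to\R^3$, and an integer $k\ge2$, such that the isometric embeddings
$$f_s=f\circ R_s,\qquad 0\le s<2\pi/k,$$
are pairwise non-congruent. In particular $f$ is flexible. Moreover, $f$ can be chosen arbitrarily close, in the $C^\infty$ topology, to a fixed analytic convex surface.
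\end{thm}

Closed convex surfaces are rigid \cite{Pog}, so the last assertion cannot be improved to convexity.

The idea is to start from a surface of revolution with a waist that is infinitesimally deformable, as in Cohn-Vossen's examples \cite{CV}. We then vary the metric \emph{among rotationally symmetric ones}. A branch of non-symmetric embeddings bifurcates from the symmetric ones, and each of them comes with its orbit under the rotations. The difficulty is that the linearized equation changes type along the two parabolic circles, and that the asymptotic lines bouncing between these circles produce small divisors.

We reduce the problem to a scalar equation in section \ref{s:dist}. In section \ref{s:rev} we introduce surfaces of revolution whose linearized operator is a bounded perturbation of $\Delta-c\,\partial_\theta^2$, and in section \ref{s:crit} we choose one for which this operator has a kernel and a spectral gap. Section \ref{s:straight} shows how to keep the asymptotic lines fixed by a change of coordinates, and section \ref{s:mixed} inverts the perturbed operators that remain. The Nash--Moser theorem is applied in section \ref{s:bif}. We prove analyticity in section \ref{s:an} and conclude in section \ref{s:end}.

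Three devices are borrowed. Dividing by the amplitude is the method of Crandall and Rabinowitz \cite{CR}. Badly approximable frequencies were used to obtain a spectral gap for nonlinear wave equations in \cite{Bam}. Normalizing a principal part by a change of variables inside a Nash--Moser scheme is familiar from water waves \cite{IPT}.

Let us finally situate the result. Flexible polyhedra were found by Connelly \cite{Con}. Trotsenko \cite{Tro} constructed infinitesimally deformable analytic surfaces of revolution; see \cite{Sev} for the question of the regularity of these deformations at the poles. Bobenko, Hoffmann and Sageman-Furnas \cite{BHS} found pairs of isometric non-congruent analytic immersed tori. Recently Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ} found uncountably many non-congruent smooth tight embeddings of one metric, and they record that no flexible smooth closed surface was known.

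The closest work is Sabitov's study of \emph{sliding bendings}, which move the points of a surface but not its locus \cite{Sab21}. He showed that a closed surface admitting one is a sphere or a torus with a metric of rotation type \cite{Sab95}. He also proved Euler's conjecture in this class of bendings for surfaces of revolution of genus zero \cite{Sab23}. The deformation in Theorem \ref{th:main} is a sliding bending: distances in $\R^3$ between points of the surface change with $s$, but the set $f_s(\Sigma)$ does not. We do not settle whether a smooth closed surface can flex through non-congruent \emph{subsets} of $\R^3$, nor the case of positive genus.

\section{The distance to the origin}\label{s:dist}

We write $t$ for the height and $\theta$ for the longitude on $\Sigma$. The round metric is
$$\sigma=\frac{dt^2}{1-t^2}+(1-t^2)\,d\theta^2,$$
with area form $dt\,d\theta$ and Laplacian $\Delta$. Norms and scalar products refer to $\sigma$, and $\|\cdot\|_j$ is the Sobolev $H^j$ norm. For a symmetric $2$-tensor $a$, put $\cof a=(\tr a)\sigma-a$ and
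$$D_au=\div(\cof a\,\nabla u)=\partial_t(a_{\theta\theta}u_t-a_{t\theta}u_\theta)+\partial_\theta(a_{tt}u_\theta-a_{t\theta}u_t).$$
For any function $h$ we have
\begin{equation}\label{eq:gauge}
hD_a(hu)=D_{h^2a}u+(hD_ah)u .
\end{equation}

Given a metric $g$ on $\Sigma$ and a function $r>0$ with $|dr|_g<1$, set
$$\gamma=\frac{g-dr^2}{r^2},\qquad J=\frac{dA_\gamma}{dA_\sigma},\qquad P(r,g)=(K_\gamma-1)J,$$
where $K_\gamma$ is the curvature of $\gamma$. If $P(r,g)=0$, there is an isometry $\iota:(\Sigma,\gamma)\to(\Sigma,\sigma)$, and $f=r\iota$ is an embedding inducing the metric $dr^2+r^2\gamma=g$. So $P=0$ is the equation to be solved.

Put also
$$q=1/r,\qquad B=\nabla^\gamma dq+q\gamma,\qquad b=B/J .$$
When $P=0$, the second fundamental form of $f$ is a nowhere vanishing multiple of $B$. One sees this by differentiating the normal vector $q\iota+d\iota(\nabla^\gamma q)$.

\begin{lemm}\label{l:lin}
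The derivative of $P$ with respect to $r$ is the symmetric operator
$$Lu=D_bu+J(\tr_\gamma B)\,u .$$
\end{lemm}

\begin{proof}
In this proof all operations refer to $\gamma$, and $\Lie$ is the Lie derivative. The variation $\delta r=u$ gives
$$\delta\gamma=dq\otimes du+du\otimes dq-2qu\gamma=\Lie_{u\nabla q}\gamma-2uB .$$
The first term changes the form $(K-1)dA$ by $\div((K-1)u\nabla q)\,dA$. In dimension two,
$$\delta(K\,dA)=-\tfrac12\div\div(\cof\delta\gamma)\,dA,$$
so the second term contributes $[\div\div(u\cof B)+u\tr B]\,dA$. Since $\div\cof B=(1-K)\nabla q$, the sum is $[\div(\cof B\,\nabla u)+u\tr B]\,dA$. In the coordinates $(t,\theta)$ this is $Lu\,dt\,d\theta$.
\end{proof}

\begin{remk}
The symmetry of $L$ reflects the variational approach to rigidity through the Hilbert--Einstein functional; see \cite{Izm}.
\end{remk}

\section{A family of surfaces of revolution}\label{s:rev}

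For $c\ge1$ consider the tensor
$$b_c=\sigma-c\,dt^2=(1-t^2)(d\theta^2-Q\,dt^2),\qquad Q(t)=\frac{c(1-t^2)-1}{(1-t^2)^2}.$$
It is indefinite for $|t|<t_c=\sqrt{1-1/c}$ and definite for $|t|>t_c$. The associated operator is $D_{b_c}=\Delta-c\,\partial_\theta^2$. We look for surfaces of revolution whose second fundamental form is proportional to $b_c$.

Take a second copy of the unit sphere, with height $z$. The radial graph $r=1/q(z)$ over it has $\gamma=\sigma$ and
$$B=m(\sigma-\Lambda\,dz^2),\qquad m=q-zq',\qquad \Lambda=-q''/m .$$
Conversely, an even analytic function $\Lambda$ on $[-1,1]$ determines even analytic functions $m,q$ with these properties, by
$$m'=z\Lambda m,\qquad q''=-\Lambda m,\qquad m(0)=q(0)=1,\quad q'(0)=0 .$$
Note that $m>0$.

Let now $t=\eta(z)$ be an odd increasing analytic diffeomorphism of $[-1,1]$, and define $\Lambda$ by
$$\frac{\Lambda(z)(1-z^2)-1}{(1-z^2)^2}=\widetilde Q(z):=Q(\eta(z))\,\eta'(z)^2 .$$
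The function $(1-z^2)\eta'/(1-\eta^2)$ is analytic and equals $1$ at $z=\pm1$. Hence $\Lambda$ is analytic on all of $[-1,1]$.

\begin{defn}
The pair $p=(c,\eta)$ is \emph{admissible} if $c>1$ and the resulting function $q$ is positive on $[-1,1]$.
\end{defn}

For such a pair we get an analytic embedding of $\Sigma$,
$$F_p(t,\theta)=\frac1{q(z)}\big(\sqrt{1-z^2}\cos\theta,\sqrt{1-z^2}\sin\theta,z\big),\qquad z=\eta^{-1}(t).$$
Let $g_p$ be the induced metric, $r_p=|F_p|$, and $L_p$ the operator of Lemma \ref{l:lin} at $(r_p,g_p)$. By construction $b=h_p^{-2}b_c$ for a positive even analytic function $h_p(t)$. So by \eqref{eq:gauge},
$$H_pu:=h_pL_p(h_pu)=\Delta u-c\,u_{\theta\theta}+V_p(t)u,$$
with $V_p$ real, even and analytic. All these objects depend continuously on $p$ in the $C^\infty$ topology, and analytically when $p$ varies in a finite-dimensional analytic family.

\begin{example}\label{ex:convex}
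For $\eta=\mathrm{id}$ we have $\Lambda=c$. If also $c=1$, then
$$q=1-\int_0^z(z-x)e^{x^2/2}dx\ge1-\sqrt e/2>0$$
and $B\ge0$. So $F_{(1,\mathrm{id})}$ is a convex surface, and $(c,\mathrm{id})$ is admissible for $c>1$ close to $1$.
\end{example}

\section{Critical modes}\label{s:crit}

In this section all functions are even in $t$. On the functions $\psi(t)e^{in\theta}$ of \emph{mode} $n$, the operator $H_p$ equals $\Delta+cn^2+V_p$ and has discrete spectrum. By the Frobenius method at the poles, its eigenvalues are simple, and each eigenfunction $\psi$ is $(1-t^2)^{|n|/2}$ times an analytic function that does not vanish at $t=\pm1$. We call $n\ge0$ \emph{critical} for $p$ if $0$ is one of these eigenvalues.

\begin{lemm}\label{l:trans}
The mode $0$ is never critical. Suppose that $n\ge2$ is critical for $(c,\eta)$, and let $v\ne0$ be a real element of $\ker L_{(c,\eta)}$ of the form $\psi\cos n\theta$. Then there is an odd polynomial $\xi$, with $\xi(\pm1)=0$, such that for $\eta_\tau=\eta\circ(\mathrm{id}+\tau\xi)$,
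$$\frac d{d\tau}\Big|_{\tau=0}\langle L_{(c,\eta_\tau)}v,v\rangle\ne0 .$$
\end{lemm}

Up to a positive factor, this number is the derivative of the vanishing eigenvalue of $H_{(c,\eta_\tau)}$.

\begin{proof}
In the coordinate $z$, the operator $L_p$ acts in mode $n$ as $mM$, where
$$M\psi=((1-z^2)\psi')'+z(1-z^2)\Lambda\psi'+\Big(2+(n^2-1+z^2)\Lambda-\frac{n^2}{1-z^2}\Big)\psi .$$
For $n=0$, the solutions of $M\psi=0$ regular at $z=1$ are the multiples of $z$, and they are odd.

Let $n\ge2$. Since $L_p$ is symmetric and kills $v$, the variations of the coordinate $z$ and of the factor $m$ do not contribute to the derivative. The variation of $\Lambda$ is $(1-z^2)(\xi\widetilde Q'+2\xi'\widetilde Q)$. So the derivative equals
$$\pi\int_{-1}^1w\,(\xi\widetilde Q'+2\xi'\widetilde Q)\,dz=-\pi\int_{-1}^1\xi\,(w\widetilde Q'+2w'\widetilde Q)\,dz,$$
where
$$w=m(1-z^2)\big[z(1-z^2)\psi\psi'+(n^2-1+z^2)\psi^2\big].$$
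Near $z=\pm1$ the bracket is equivalent to $(n^2-n)\psi^2$. Thus $w$ is even and analytic, and vanishes there to order exactly $n+1$, while $\widetilde Q$ has double poles. This justifies the integration by parts, and shows that $\widetilde Qw^2$ is not constant. Hence $w\widetilde Q'+2w'\widetilde Q=(\widetilde Qw^2)'/w$ is a nonzero odd analytic function on $[-1,1]$. The Weierstrass approximation theorem provides $\xi$.
\end{proof}

The high modes are governed by the arithmetic of $\sqrt c$ and by the numbers
$$\overline V=\frac1{2\pi}\int_0^{2\pi}V_p(t_c\sin x)\,dx,\qquad \kappa(p)=\frac{1+4\overline V}{4\sqrt c}.$$

\begin{lemm}\label{l:gap}
Suppose that $\varrho=2\sqrt c$ is a root of an integral quadratic polynomial of non-square discriminant $d$, and that $\kappa(p)\sqrt d\notin\Z\setminus\{0\}$. Then the eigenvalues of $H_p$ in the modes of large $|n|$ are bounded away from $0$.
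\end{lemm}

\begin{proof}
Otherwise there are unit eigenfunctions $u$, in a sequence of modes $n\to+\infty$, whose eigenvalues tend to $0$. The normalized spherical harmonics $Y_{l,n}$, $l=n,n+2,\dots$, are eigenfunctions of $D_{b_c}$ with eigenvalues $\lambda_{l,n}=cn^2-l(l+1)$. These are spaced more than $4n$ apart, and $\|D_{b_c}u\|_0$ is bounded. So, up to a phase, $u=Y_{l,n}+o(1)$ in $L^2$, for an index $l$ such that $\lambda_{l,n}$ is bounded. In particular $l/n\to\sqrt c$. Taking the scalar product of $H_pu$ with $Y_{l,n}$ gives
$$\lambda_{l,n}+\langle V_pY_{l,n},Y_{l,n}\rangle\to0 .$$

For all $l\ge n$, of either parity, we have
$$tY_{l,n}=a_{l+1}Y_{l+1,n}+a_lY_{l-1,n},\qquad a_l^2=\frac{l^2-n^2}{4l^2-1}.$$
Along our sequence $a_{l+j}\to t_c/2$ for each fixed $j$. Hence $\langle V Y_{l,n},Y_{l,n}\rangle$ tends to the mean of $V(t_c\sin x)$ for every polynomial $V$, and so for every continuous $V$. Thus $\lambda_{l,n}\to-\overline V$.

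With $x=2l+1$, this reads $x^2-\varrho^2n^2\to1+4\overline V$, whence $n(x-\varrho n)\to\kappa(p)$. Write the given polynomial as $a(X-\varrho)(X-\varrho')$. The numbers $a(x-\varrho n)(x-\varrho'n)$ are nonzero integers, and they converge to $a(\varrho-\varrho')\kappa(p)=\pm\kappa(p)\sqrt d$. This is a contradiction.
\end{proof}

From these two lemmas we deduce the surface from which we shall bifurcate.

\begin{prop}\label{p:base}
Every admissible pair is a limit of admissible pairs $p_0=(c,\eta)$ with the following properties. The number $\sqrt c$ is a quadratic irrational. There is an integer $k\ge2$ such that, on the space $\cH$ of $L^2$ functions even in $t$ and $2\pi/k$-periodic in $\theta$, the kernel of $H_{p_0}$ is spanned by two functions $\psi(t)e^{\pm ik\theta}$, and $H_{p_0}$ has a bounded inverse on their orthogonal complement.
\end{prop}

\begin{proof}
Fix $\eta$ and let $c$ vary in a short interval $[c_1,c_2]$. In mode $n$ the ordered eigenvalues are continuous in $c$. By the min-max principle they lie within $C=\max_c\|V_{(c,\eta)}\|_\infty$ of the numbers $\lambda_{l,n}$. For large $n$ there is $l\ge n$, of the same parity as $n$, with
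$$c_1n^2+C<l(l+1)<c_2n^2-C .$$
The corresponding eigenvalue changes sign, so $n\ge 2$ is critical for some $p=(c,\eta)$ with $c_1<c<c_2$.

By Lemma \ref{l:trans} and the implicit function theorem, $n$ stays critical along a continuous curve $c'\mapsto(c',\eta_{\tau(c')})$ through $p$. Since $\sqrt{8/5}$ is irrational, we can choose $d\in\{5,8\}$ with $\kappa(p)\sqrt d\notin\Z\setminus\{0\}$. This condition persists near $p$. The roots of integral quadratic polynomials of discriminant $d$ form a nonempty set of irrationals stable under $GL_2(\Z)$, hence a dense subset of $\R$. So the curve contains points $p_0$, arbitrarily close to $p$, to which Lemma \ref{l:gap} applies.

Such a $p_0$ has finitely many critical modes. Let $k\ge n$ be the largest. Then none of $0,2k,3k,\dots$ is critical, and Lemma \ref{l:gap} gives the bounded inverse.
\end{proof}

From now on $p_0=(c,\eta)$ and $k$ are fixed, and we write $b_0,h_0,H_0,V_0$ for $b_c,h_{p_0},H_{p_0},V_{p_0}$. We take $\psi$ real and put $v_0=h_0\psi\cos k\theta$, an element of $\ker L_{p_0}$. We denote by $\Pi$ the orthogonal projection of $\cH$ onto $\ker H_0$, and by $\Omega$ the closed band $|t|\le t_c$. The group generated by $R_{2\pi/k}$ and $t\mapsto-t$ is called $\Gamma_0$. Adding $\theta\mapsto-\theta$ gives a group $\Gamma$.

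\section{Straightening the asymptotic lines}\label{s:straight}

The gap in Proposition \ref{p:base} is not stable under perturbation of the characteristics of $H_0$ in $\Omega$. We shall undo such perturbations by changing coordinates and adjusting $c$. This section solves the corresponding linear problem. We use the language of tame spaces and tame maps from \cite{Ham}.

The tensor $b_0$ vanishes nowhere. Put
$$\ell(a)=\frac{\langle a,b_0\rangle}{\langle b_0,b_0\rangle}\quad\text{(pointwise)},\qquad a^\perp=a-\ell(a)b_0 ,$$
and let $E$ be the rank two bundle $\ker\ell$. These operations are extended complex linearly.

\begin{lemm}\label{l:coh}
There are tame linear maps $y\mapsto X(y)$ and $y\mapsto\mu(y)$, from smooth sections of $E$ over $\Omega$ to vector fields on $\Sigma$ and to numbers, such that
$$(\Lie_{X(y)}b_0)^\perp+\mu(y)\,(dt^2)^\perp=y\quad\text{on }\Omega .$$
They commute with the rotations, with $\Gamma$ and with complex conjugation, and $\mu((dt^2)^\perp)=1$.
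\end{lemm}

\begin{proof}
On $\Omega$, the condition $a^\perp=0$ means $a_{t\theta}=a_{tt}+Qa_{\theta\theta}=0$. For $X=\alpha\partial_\theta+\beta\partial_t$ the equation therefore becomes
$$\alpha_t-Q\beta_\theta=y_1,\qquad 2Q\beta_t+Q'\beta-2Q\alpha_\theta=y_0,$$
where $y_1=y_{t\theta}/(1-t^2)$ and $y_0=(\mu-y_{tt}-Qy_{\theta\theta})/(1-t^2)$.

We solve it in each mode $n$. We keep the same letters for the Fourier coefficients, and write $y_n$ for the coefficient of $y$. The function $\nu=\sqrt Q$ vanishes like a square root at $\pm t_c$, and
$$I:=\int_{-t_c}^{t_c}\nu\,dt=\pi(\sqrt c-1).$$
In terms of $a^\pm=\alpha\pm\nu\beta$, the system reads
$$(a^\pm)'\mp in\nu a^\pm=y_1\pm\frac{y_0}{2\nu},$$
with integrable right-hand sides. A smooth solution must satisfy $a^+=a^-$ at both ends, and we impose this.

Let $a_*$ be the common value at $-t_c$. For $n\ne0$, the condition at $t_c$ prescribes $\sin(nI)\,a_*$, with a value that is $O(\|y_n\|_{C^0})$. Since $\sqrt c$ is a quadratic irrational, $|\sin nI|\ge C^{-1}/|n|$. So there is a unique solution, and $\|\alpha\|_{C^0}\le C|n|\,\|y_n\|_{C^0}$. For $n=0$ the condition is $\int y_0/\nu\,dt=0$. It determines $\mu$, and we fix the free constant by $\alpha(0)=0$.

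It remains to bound derivatives. By symmetry we work on $[0,t_c]$, with $x=t_c-t$. There $\nu$ is $\sqrt x$ times a smooth positive function. We integrate $(\nu\beta)'=in\nu\alpha+y_0/(2\nu)$ from $t_c$. This expresses $\beta$, up to fixed smooth factors, as a sum of two terms
$$x^{-1/2}\int_0^x\xi^{-1/2}u_0(\xi)\,d\xi,\qquad x^{-1/2}\int_0^x\xi^{1/2}u_1(\xi)\,d\xi,$$
where $u_0$ and $u_1$ are fixed smooth multiples of $y_0$ and $n\alpha$. The first term equals $\int_0^1\xi^{-1/2}u_0(x\xi)\,d\xi$, so its $C^j$ norm is controlled by that of $u_0$. The second has derivative $u_1(x)-\frac12\int_0^1\xi^{1/2}u_1(x\xi)\,d\xi$, so its $C^{j+1}$ norm is controlled by the $C^j$ norm of $u_1$.

Together with $\alpha'=inQ\beta+y_1$, this shows that $\alpha,\beta$ are smooth and that $M_j=\|(\alpha,\beta)\|_{C^j}$ satisfies
$$M_0\le C(1+|n|)^2\|y_n\|_{C^0},\qquad M_{j+1}\le C_j\big((1+|n|)M_j+\|y_n\|_{C^{j+1}}\big).$$
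Summing over $n$ gives $\|X\|_{C^j(\Omega)}\le C_j\|y\|_{C^{j+4}(\Omega)}$. The symmetry properties and the value of $\mu((dt^2)^\perp)$ follow from uniqueness. Finally we extend $\alpha$ and $\beta$ in the variable $t$ by Seeley's operator \cite{See}, symmetrically at $\pm t_c$, and cut off away from the poles.
\end{proof}

The same extension procedure gives a tame linear operator $\cE$ that extends sections of $E$ from $\Omega$ to $\Sigma$ and has the same symmetries.

\section{An operator of mixed type}\label{s:mixed}

We now show that the gap survives perturbations of the principal part that vanish on $\Omega$. Write $D=\Delta-c\,\partial_\theta^2$, and let $\cD=\{u\in\cH: Du\in\cH\}$ with the norm $\|u\|_\cD=\|u\|_0+\|Du\|_0$. Spherical harmonics diagonalize $D$, so smooth functions are dense in $\cD$. By Proposition \ref{p:base}, $H_0+\Pi:\cD\to\cH$ is an isomorphism.

\begin{lemm}\label{l:weight}
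If the smooth symmetric tensor $e$ vanishes on $\Omega$, then $\|D_eu\|_0\le C\|e\|_{C^3}\|u\|_\cD$.
\end{lemm}

\begin{proof}
We may assume $u$ smooth. The function $\omega=\max(0,1-c(1-t^2))$ is comparable to the distance to $\Omega$. So $|e|\le C\|e\|_{C^3}\omega^3$ and $|\nabla e|\le C\|e\|_{C^3}\omega^2$, and it suffices to bound $\omega^3\nabla^2u$ and $\omega^2\nabla u$ in $L^2$.

Where $\omega>0$, the quadratic form of $-D$ has density
$$(1-t^2)|u_t|^2+\frac{\omega}{1-t^2}|u_\theta|^2\ge\omega|\nabla u|^2 .$$
For $j\ge2$, integration by parts therefore gives
$$\int\omega^{j+1}|\nabla u|^2\le-\operatorname{Re}\int\omega^j\,\bar u\,Du+\frac12\int(\Delta\omega^j)|u|^2 .$$
With $j=2$ we get $\|\omega^{3/2}\nabla u\|_0\le C\|u\|_\cD$. Next we apply the inequality to $u_\theta$ with $j=5$, and integrate by parts in $\theta$:
$$\|\omega^3\nabla u_\theta\|_0^2\le\|\omega^3u_{\theta\theta}\|_0\|Du\|_0+C\|\omega^{3/2}u_\theta\|_0^2 .$$
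Since $|u_{\theta\theta}|\le|\nabla u_\theta|$, it follows that $\|\omega^3u_{\theta\theta}\|_0\le C\|u\|_\cD$. Hence
$$\Delta(\omega^3u)=\omega^3(Du+c\,u_{\theta\theta})+2\nabla\omega^3\cdot\nabla u+u\,\Delta\omega^3$$
has $L^2$ norm at most $C\|u\|_\cD$. This bounds $\|\omega^3u\|_2$, and then $\|\omega^3\nabla^2u\|_0$.
\end{proof}

\begin{prop}\label{p:inv}
Let $e$ be a symmetric tensor vanishing on $\Omega$ and $W$ a function, both smooth, complex and $\Gamma_0$-invariant. If $\|e\|_{C^3}+\|W\|_{C^0}$ is small enough, then
$$T=H_0+\Pi+D_e+W$$
is invertible on smooth $\Gamma_0$-invariant functions. The map $(e,W,y)\mapsto T^{-1}y$ is smooth tame and holomorphic.
\end{prop}

\begin{proof}
Put $N_j=\|e\|_{C^{j+3}}+\|W\|_{C^j}$. By Lemma \ref{l:weight} and a Neumann series, $T:\cD\to\cH$ is invertible when $N_0$ is small. Let $y$ be smooth and $u=T^{-1}y$.

The function $R_s^*u$ solves the equation with data $R_s^*(e,W,y)$. It therefore depends smoothly on $s$ in $\cD$, which means that all the $\partial_\theta^ju$ lie in $\cD$. The tensors $\partial_\theta^ie$ also vanish on $\Omega$, so differentiating the equation gives
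$$\|\partial_\theta^ju\|_\cD\le C_j\Big(\|y\|_j+\sum_{i=1}^jN_i\|\partial_\theta^{j-i}u\|_\cD\Big).$$
By induction and interpolation,
\begin{equation}\label{eq:tang}
\|\partial_\theta^ju\|_\cD\le C_j(\|y\|_j+N_j\|y\|_0).
\end{equation}

To obtain the other derivatives, write the equation as
$$(\Delta+D_e)u=y+c\,u_{\theta\theta}-(V_0+W+\Pi)u .$$
The operator on the left is elliptic on all of $\Sigma$. If all the $\partial_\theta^iu$ lie in $H^j$, then elliptic regularity, applied successively to this equation and its $\theta$-derivatives, puts them all in $H^{j+2}$. So $u$ is smooth. We now combine the usual elliptic estimate
$$\|u\|_{j+2}\le C_j\big(\|(\Delta+D_e)u\|_j+(1+N_j)\|u\|_0\big)$$
with the inequality
$$\|u_{\theta\theta}\|_j\le\delta\|u\|_{j+2}+C_{j,\delta}\|\partial_\theta^{j+2}u\|_0,$$
which is Young's inequality in the basis $Y_{l,n}$. Absorbing lower-order terms by interpolation and using \eqref{eq:tang}, we get
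$$\|u\|_{j+2}\le C_j(\|y\|_{j+2}+N_{j+2}\|y\|_0).$$
Continuity follows from this estimate and the resolvent identity. A continuous tame family of inverses of a smooth tame family is smooth tame \cite[Theorem II.3.1.1]{Ham}. Its derivative $-T^{-1}(\delta T)T^{-1}$ is complex linear in $(\delta e,\delta W)$.
\end{proof}

\section{Bifurcation}\label{s:bif}

We use the implicit function theorem with quadratic error.

\begin{thm}[{Hamilton \cite[Theorem III.3.3.1]{Ham}}]\label{th:ham}
Let $\cF(\zeta,\eps)$ be a smooth tame map from an open subset of a product of tame Fr\'echet spaces to a tame Fr\'echet space, with $\cF(\zeta_0,0)=0$. Suppose that near $(\zeta_0,0)$ there are smooth tame families of linear maps $\mathcal V(\zeta,\eps)$ and of bilinear maps $\mathcal Q(\zeta,\eps)$ such that
$$\partial_\zeta\cF\,(\mathcal Vy)=y+\mathcal Q(\cF,y)\quad\text{for all }y .$$
Then every neighbourhood of $\zeta_0$ contains a solution of $\cF(\zeta,\eps)=0$ for all sufficiently small $\eps$.
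\end{thm}

We apply it in spaces of functions analytic in $\theta$. Decompose a function or tensor field on $\Sigma$ or $\Omega$ as $u=\sum u_n$, where $R_s^*u_n=e^{ins}u_n$. For each type of field, let $\cA$ be the space of real $\Gamma$-invariant $u$ for which all the norms $(\sum e^{2|n|}\|u_n\|_j^2)^{1/2}$ are finite. It is a tame space, since $u\mapsto\sum e^{|n|}u_n$ identifies it with the space of smooth real $\Gamma$-invariant fields.

For $u\in\cA$ and $|\operatorname{Im}s|\le1$, the sum $u^s=\sum e^{ins}u_n$ is a smooth complex $\Gamma_0$-invariant field. It is continuous in $s$ and holomorphic inside the strip, and the norms of $\cA$ are equivalent to $\sup_s\|u^s\|_j$. Let $\mathcal N$ be a holomorphic smooth tame map on complex $\Gamma_0$-invariant fields, commuting with rotations, with $\Gamma$ and with conjugation. Then $\mathcal N(u^s)$ is the holomorphic continuation of $R_s^*\mathcal N(u)$. So $\mathcal N$ induces a smooth tame map on $\cA$, wherever all the $u^s$ lie in its domain. This applies to the nonlinear differential operators below, and to the operators of sections \ref{s:straight} and \ref{s:mixed}.

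Let $\xi$ be the polynomial given by Lemma \ref{l:trans} for $v_0$. We now let $p=(p_1,p_2)\in\R^2$, close to $0$, stand for the pair $(c+p_1,\eta_{p_2})$. The unknown is $\zeta=(v,Y,p)$, where $v\in\cA$ is a function and $Y\in\cA$ is a small tangent vector field. For real $\eps$ close to $0$, set
$$\Psi(x)=\frac{x+Y(x)}{\sqrt{1+Y(x)\cdot Y(x)}},\qquad \hat g=\Psi^*g_p,\qquad r=r_p\circ\Psi+\eps v .$$
Since $g_p$ and $r_p$ are analytic in $(p,x)$, these formulas make sense for small complex $Y$ and $p$, and they are holomorphic.

Let $b$ and $L$ be associated with $(r,\hat g)$, and put
$$h=\ell(b)^{-1/2},\qquad e=h^2b-b_0 .$$
Then $e$ is a section of $E$, and by \eqref{eq:gauge}
$$hL(hu)=(H_0+D_e+W)u$$
for a function $W$. Both $e$ and $W$ vanish when $\eps=0$, $Y=0$ and $p=0$. We define
$$\cF_1=\eps^{-1}P(r,\hat g),\qquad \cF_2=e|_\Omega .$$
Because $P(r_p\circ\Psi,\hat g)=0$, we have $\cF_1=\int_0^1\partial_rP(r_p\circ\Psi+\tau\eps v,\hat g)\,v\,d\tau$. So $\cF=(\cF_1,\cF_2)$ is smooth tame across $\eps=0$. It vanishes at $\eps=0$ and $\zeta_0=(v_0,0,0)$.

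\begin{prop}\label{p:bif}
Every neighbourhood of $\zeta_0$ contains a solution of $\cF(\zeta,\eps)=0$ for all sufficiently small $\eps$.
\end{prop}

\begin{proof}
Given a function $u$, a vector field $X$ and $\delta p\in\R^2$, consider the variation of $\zeta$ defined by
$$\delta v=u+Xv,\qquad \delta\Psi=d\Psi(X),\qquad \delta p .$$
It is a smooth tame function of $(\zeta,u,X,\delta p)$, linear in the last three arguments.

The part due to $X$ is an infinitesimal reparametrization: $\delta r=Xr$ and $\delta\hat g=\Lie_X\hat g$. It changes $\cF_1$ by $\div(\cF_1X)$. It changes $b$ by $\Lie_Xb$ plus a multiple of $b$, and hence changes $e$ by
$$\Lie_X(h^2b)-\ell(\Lie_X(h^2b))\,h^2b=(\Lie_Xb_0)^\perp+(\Lie_Xe)^\perp-\ell(\Lie_X(h^2b))\,e .$$
The tensor $e'=e-\cE\cF_2$ vanishes on $\Omega$, and so does $\Lie_Xe'$. Write $A_i=\partial_p\cF_i$, and let $G$ be the derivative of $e|_\Omega$ with respect to $r$. We obtain
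\begin{align*}
\delta\cF_1&=h^{-1}(H_0+D_{e'}+W)(u/h)+A_1\delta p+\big[h^{-1}D_{\cE\cF_2}(u/h)+\div(\cF_1X)\big],\\
\delta\cF_2&=(\Lie_Xb_0)^\perp+\eps Gu+A_2\delta p+\big[(\Lie_X\cE\cF_2)^\perp-\ell(\Lie_X(h^2b))\,\cF_2\big].
\end{align*}
The brackets are bilinear in $\cF$ and $(u,X)$, so they are quadratic errors in the sense of Theorem \ref{th:ham}. It suffices to solve $\delta\cF=(y_1,y_2)$ with the brackets omitted.

Near $(\zeta_0,0)$, Proposition \ref{p:inv} applies to $T=H_0+\Pi+D_{e'}+W$. Set
$$u=hT^{-1}\big(h(y_1-A_1\delta p)\big),\qquad y'=y_2-\eps Gu-A_2\delta p,\qquad X=X(y'),$$
with $X(\cdot)$ as in Lemma \ref{l:coh}. Both equations then hold provided that
\begin{equation}\label{eq:two}
\Pi(u/h)=0,\qquad \mu(y')=0 .
\end{equation}
On real $\Gamma$-invariant functions $\Pi$ has rank one. So \eqref{eq:two} is a system of two linear equations for $\delta p\in\R^2$.

At $(\zeta_0,0)$ we have $\Pi T^{-1}=\Pi$. Also, for $\eps=0$ and $Y=0$ the tensor $b$ is proportional to $b_0-p_1dt^2$, so $A_2\delta p=-\delta p_1(dt^2)^\perp$ at this point. The system there reads
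$$\langle(\partial_pL_p\cdot\delta p)\,v_0,v_0\rangle=\langle y_1,v_0\rangle,\qquad \delta p_1=-\mu(y_2).$$
It is invertible, because the coefficient of $\delta p_2$ in the first equation is nonzero by Lemma \ref{l:trans}. It remains invertible nearby. Thus $\delta p$, $u$ and $X$ are smooth tame functions of $(\zeta,\eps,y_1,y_2)$, linear in $(y_1,y_2)$, and Theorem \ref{th:ham} applies.
\end{proof}

Fix a solution with $\eps\ne0$ small and $\zeta$ close to $\zeta_0$. Then $\Psi$ is a $\Gamma$-equivariant diffeomorphism, and the smooth $\Gamma$-invariant function
\begin{equation}\label{eq:sol}
\tilde r=r\circ\Psi^{-1}=r_p+\eps\,v\circ\Psi^{-1}
\end{equation}
satisfies $P(\tilde r,g_p)=0$. By section \ref{s:dist}, we get a smooth isometric embedding $f=\tilde r\iota$ of $(\Sigma,g_p)$.

\section{Analyticity}\label{s:an}

So far we only know that $r$ and $\Psi$ are analytic in $\theta$. This is enough, because the parallels are not characteristic.

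\begin{prop}\label{p:an}
The embedding $f$ is real-analytic.
\end{prop}

\begin{proof}
Let $\mathbf n$ be the unit normal of $f$ and $\mathrm{II}$ its second fundamental form. The function $\rho=\tilde r^2/2=|f|^2/2$ satisfies $\nabla^2\rho-g_p=(f\cdot\mathbf n)\mathrm{II}$. It therefore solves Darboux's equation
$$\det\nolimits_{g_p}(\nabla^2\rho-g_p)=K_{g_p}\,(2\rho-|\nabla\rho|^2),$$
in which all operations refer to the analytic metric $g_p$. The pullback of $\nabla^2\rho-g_p$ by $\Psi$ is a nowhere vanishing multiple of $b$, and $b$ is close to $h_0^{-2}b_0$. So the equation is elliptic near the poles, and $\rho$ is analytic there \cite{Mor}.

Let $(t_1,\theta_1)$ be any other point. The curve $\theta\mapsto\Psi(t_1,\theta)$ is analytic, and so are $\rho$ and $d\rho$ along it, since $r$ and $Y$ belong to $\cA$. It is non-characteristic, since $b_{\theta\theta}\ne0$. The Cauchy--Kovalevskaya theorem gives an analytic solution $\rho'$ near $\Psi(t_1,\theta_1)$ with the same Cauchy data.

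The functions $\rho\circ\Psi$ and $\rho'\circ\Psi$ are smooth in $t$ and holomorphic in $\theta$, on a disc $|\theta-\theta_1|\le2\delta$. Both solve Darboux's equation for $\hat g$, which can be solved for the second $t$-derivative. Let $u$ be their difference and $U=(u,u_t,u_\theta)$. For $\delta$ and $|t-t_1|$ small, $U$ satisfies a linear system
$$U_t=M_1U_\theta+M_0U,\qquad U|_{t=t_1}=0,$$
with bounded coefficients that are holomorphic in $\theta$. Integrate this $j$ times in $t$, each time using Cauchy's inequality with a loss $\delta/j$ in the radius of the disc. We get
$$\sup_{|\theta-\theta_1|\le\delta}|U(t,\theta)|\le\frac{(Cj|t-t_1|/\delta)^j}{j!}\,\sup|U| .$$
For $t$ close to $t_1$ this tends to $0$ as $j\to\infty$. So $\rho=\rho'$ near $\Psi(t_1,\theta_1)$.

Thus $\tilde r$ is analytic, and so is the corresponding metric $\gamma$. Finally $\iota$ is analytic, being an isometry between analytic metrics.
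\end{proof}

\section{Sliding and the twelve surfaces}\label{s:end}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $g=g_p$ and $f$ as above. The maps $f_s=f\circ R_s$ are isometric embeddings of $(\Sigma,g)$, jointly analytic in $(s,x)$.

We first show that the centre of mass of $f$ is the origin. Each element of $\Gamma$ preserves $\tilde r$ and $\gamma$, so it is transported by $f$ to a linear isometry of $\R^3$ that fixes the centre of mass. The isometry corresponding to $R_{2\pi/k}$ fixes only the line through the images of the poles. The isometry corresponding to $t\mapsto-t$ exchanges these images, and so reverses that line. Hence the centre of mass is $0$, for $f$ and therefore for every $f_s$.

If $f_s=A\circ f_{s'}$ for an isometry $A$, it follows that $A(0)=0$. Taking norms gives $\tilde r\circ R_{s-s'}=\tilde r$. In \eqref{eq:sol}, $r_p$ is rotation invariant and $v\circ\Psi^{-1}$ is close to $v_0$. So $\tilde r$ has a nonzero component of mode $k$, and therefore $k(s-s')\in2\pi\Z$.

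Finally, $\tilde r$ and $\gamma$ can be taken as close as we like to the corresponding data of $F_{p_0}$. Normalizing $\iota$ at the north pole, the same is then true of $f$ and $F_{p_0}$. By Proposition \ref{p:base}, $F_{p_0}$ can be taken arbitrarily close to the convex surface of Example \ref{ex:convex}.
\end{proof}

The same metric $g$ is induced by the surface of revolution $F_p$. This gives an embedded example of genus zero for the problem solved with immersed tori in \cite{BHS}.

\begin{cor}
There is an analytic embedded sphere of revolution that is isometric to an analytic embedded sphere which is not a surface of revolution.
\end{cor}

\begin{proof}
The curvature of $g$ changes sign, so its only Killing fields are the multiples of $\partial_\theta$. If $f(\Sigma)$ were a surface of revolution, the rotations about its axis would induce the $R_s$, and all the $f_s$ would be congruent.
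\end{proof}

We can now return to the question raised in \cite{Sev}.

\begin{cor}
The field $\dot f=\partial_\theta f$ is a nontrivial analytic infinitesimal isometric deformation of $f$. The map $\phi=(f:1:\dot f:-f\cdot\dot f)$ is an analytic totally isotropic embedding of the sphere, and both its Gauss maps $\phi_\pm$ are immersions on a dense open set.
\end{cor}

\begin{proof}
Equation \eqref{eq:inf} expresses that $\partial_\theta$ is a Killing field of $g$. If $\dot f=a\times f+b$, then $\partial_sf_s=a\times f_s+b$, and the $f_s$ would be congruent. So $\dot f$ is nontrivial, which means that $\phi_+$ is not constant \cite[\S6]{Sev}. For analytic data on a closed surface, it is shown in \cite[\S10]{Sev} that $\phi_-$ has rank two on a dense open set, and that the same holds for $\phi_+$ if it is not constant.
\end{proof}

The differential triality and Darboux's theorem on the twelve surfaces thus apply on a dense open subset of this sphere.

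\begin{remk}
On a sphere, ``on a dense open set'' cannot be replaced by ``everywhere''. If $\phi_\pm$ were both immersions, the two second fundamental forms of $\phi$ would be nondegenerate and apolar \cite[\S11]{Sev}. One of them would then be indefinite everywhere, and would define a line field on the sphere.
\end{remk}

\end{document}
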